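\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,slashed}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\D}{\slashed{D}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{A sharp existence criterion for the zero mode equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The known sharp criteria for the zero mode equation $\D\varphi=iA\cdot\varphi$ are necessary conditions. We prove a sharp sufficient condition in dimension three. Let $2\pi\mu(A)$ be the largest mean flux of the magnetic field through the fibres of a conformal Hopf fibration. If $A\in L^3$ has positive helicity and is not a gradient, then $tA$ has a zero mode for some
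\[0<t\le \frac{3}{2\mu(A)},\]
and the first such $t$ equals this bound only for the Loss--Yau field, up to symmetries. For an arbitrary smooth field we prove an estimate of Aharonov--Casher type: the segment $\{tA:0<t\le1\}$ carries at least $(\frac12-\epsilon)\mu(A)^2-C_\epsilon(1+\|\curl A_-\|^2_{\dot H^{-1/2}})$ zero modes, where $A_-$ is the part of negative helicity. The constant $\frac12$ is optimal. We also show that higher integrability of zero modes fails at the endpoint $L^{n/(n-1)}$.
\end{abstract}

\maketitle

\section{Introduction}

A non-trivial solution $\varphi$ of
\begin{equation}\label{zm}
\D\varphi=iA\cdot\varphi\qquad\text{on }\Sp^3
\end{equation}
is called a zero mode of the real vector field $A$. By conformal invariance this is the same problem as $\sigma\cdot(-i\nabla-A)\varphi=0$ on $\R^3$, whose solutions cause the collapse of atoms of large nuclear charge \cite{FLL}. In the plane, the theorem of Aharonov and Casher \cite{AC} produces zero modes from the total flux. In space, zero modes are exceptional \cite{BE,El}, and one asks for which couplings $t$ the field $tA$ has one. We set
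\[
t_1(A):=\min\{t>0: tA\text{ has a zero mode}\},\qquad
Z(A):=\sum_{0<t\le1}\dim\{\text{zero modes of }tA\},
\]
with $t_1(A)=\infty$ if there is no such $t$. Zero modes are required to lie in some $L^p$ with $p>\frac32$.

Lower bounds for $t_1$ are now well understood. One has
\begin{equation}\label{necessary}
t_1(A)\ge\frac{3(2\pi^2)^{1/3}}{2\|A\|_{L^3}},\qquad
t_1(A)\ge\frac{3(2\pi^2)^{2/3}}{\|\curl A\|_{L^{3/2}}}.
\end{equation}
The first bound is due to Frank and Loss \cite{FL2}. Its version on spin manifolds, in terms of the Yamabe constant, is due to Reu\ss{} \cite{Re}, and Wang and Zhang \cite{WZ1} gave a shorter proof and classified equality. The second improves \cite{FL1} by a factor two and is proved in \cite{WZ2}; see also \cite{WZ3} and the account in \cite{Me} of further work of Frank and Loss. Both bounds are attained by the field of Loss and Yau \cite{LY}.

Much less is known in the opposite direction. There are special constructions, such as \cite{LY,AMN,ES}. For a smooth field with $\int\ip{A}{\curl A}\neq0$, the spectral flow asymptotics of Taubes \cite{Ta} give zero modes at large coupling, with a threshold that depends on the $C^3$ norm of $A$. No condition on size alone can suffice, since some fields have no zero mode at any coupling \cite[Theorem 1.3]{Me}. The aim of this paper is to give a sharp, conformally invariant upper bound for $t_1$, and a lower bound for $Z$ that does not involve the smoothness of the field.

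We identify vector fields with one-forms. The eigenvalues of $\curl$ on divergence-free fields are the integers $k$ with $|k|\ge2$. Let $E_k$ be the eigenspaces, and write
\[
A=df+A_++A_-,\qquad A_\pm=\sum_{k\ge2}a_{\pm k},\qquad a_k\in E_k .
\]
We say that $A$ has \emph{positive helicity} if $A_-=0$. This plays the role of a sign condition on a planar magnetic field. We measure its failure by
\[
\cE_-(A):=\sum_{k\ge2}k\,\|a_{-k}\|_{L^2}^2=\|\curl A_-\|_{\dot H^{-1/2}}^2 .
\]
The elements of $E_2$ have constant length, and those of length one are called \emph{Hopf fields}. Fix a Hopf field $\xi$. The Loss--Yau field is $\frac32\xi$. Define
\begin{equation}\label{mu}
\mu(A):=\sup_\Phi\frac1{2\pi^2}\int_{\Sp^3}\ip{\Phi^*A}{\xi},
\end{equation}
where $\Phi$ runs over the orientation preserving conformal maps of $\Sp^3$. The orbits of $\xi$ are great circles, and the quantity under the supremum is the mean flux of $d\Phi^*A$ through them, in units of $2\pi$. Our main result is the following.

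\begin{theorem}\label{main}
Let $A\in L^3(\Sp^3)$ have positive helicity and not be a gradient. Then $0<\mu(A)<\infty$ and
\begin{equation}\label{mainineq}
t_1(A)\le\frac{3}{2\mu(A)}.
\end{equation}
Equality holds if and only if $A=c\,\Phi^*\xi+df$ for a constant $c>0$, an orientation preserving conformal map $\Phi$ and a function $f$.
\end{theorem}

Thus every non-trivial magnetic field in this infinite-dimensional linear space has a zero mode at some coupling, and the Loss--Yau field is extremal for existence as well as for non-existence. On $\R^3$ the theorem gives the following test (Remark \ref{flat}). Suppose that $A\in L^3$ satisfies $ik\times\hat A(k)=|k|\hat A(k)$, and that
\begin{equation}\label{test}
\int_{\R^3}A\cdot B_{\rm LY}\ \ge\ \int_{\R^3}A_{\rm LY}\cdot B_{\rm LY}=9\pi^2
\end{equation}
for some conformal image $A_{\rm LY}$ of the Loss--Yau field, where $B_{\rm LY}=\curl A_{\rm LY}$. Then $tA$ has a zero mode for some $t\in(0,1]$.

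The second theorem makes no assumption on the helicity.

\begin{theorem}\label{general}
Let $A$ be a smooth vector field on $\Sp^3$.
\begin{enumerate}
\item If $m:=|a_2|>0$ and $\frac3{2m}+\frac23\|A_-\|_{L^\infty}\le1$, then $t_1(A)\le1$.
\item For every $\epsilon>0$ there is a constant $C_\epsilon$, independent of $A$, such that
\begin{equation}\label{count}
Z(A)\ge\Big(\frac12-\epsilon\Big)\mu(A)^2-C_\epsilon\big(1+\cE_-(A)\big).
\end{equation}
The constant $\frac12$ cannot be increased.
\end{enumerate}
\end{theorem}

All quantities in \eqref{count} are gauge and conformally invariant. The estimate is sharp only to leading order, and we do not determine the best dependence on $A_-$ in either part. Some dependence is necessary, by the examples in \cite{Me} together with Theorem \ref{main} and its mirror image.

The difficulty is that $\D-iA\cdot$ is unbounded in both directions, so a test spinor does not give an upper bound for an eigenvalue. We instead follow the eigenvalues along the flow $\partial_sA_s=\curl A_s$, which for positive helicity joins $0$ at $s=-\infty$ to $A$ at $s=0$. We prove that every eigenvalue in $(-\frac32,\frac32)$ satisfies
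\begin{equation}\label{speed}
\dot\lambda\le-(3-2|\lambda|).
\end{equation}
For $s\to-\infty$ the first positive eigenvalue is determined by the Hopf component of $A$, and \eqref{speed} then forces it to reach zero at the correct time.

Several ingredients have earlier sources. The flow is the self-duality equation on a cylinder, and the fact that eigenvalues cross zero in only one direction is a form of the vanishing theorem of Atiyah, Hitchin and Singer \cite{AHS}. The use of spectral flow to bound Dirac eigenvalues from above goes back to Vafa and Witten \cite{VW}. The Schr\"odinger--Lichnerowicz formula alone gives half of the speed \eqref{speed} at $\lambda=0$. A corresponding gain of a factor two is the point of the lower bounds in \cite{WZ2,WZ3}. We obtain it by expressing the spinor through its current, as in \cite{LY}, and applying Raychaudhuri's identity \cite{Ra} to the direction of the current.

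Finally, Wang and Zhang \cite{WZ1} ask whether a zero mode in $L^{n/(n-1)}$ with $A\in L^n$ must have higher integrability. We show in the Appendix that the answer is no for every $n\ge3$.

\medskip
\noindent\emph{Organization of the paper.} Section 2 collects the facts we need about the equation and its conformal invariants. Section 3 proves \eqref{speed}. Theorem \ref{main} and Theorem \ref{general}(1) are proved in Section 4, and the counting estimate in Section 5. Section 6 contains a non-abelian version and two questions.

\section{The zero mode equation}

\subsection{The Dirac operator on $\Sp^3$}
Put $\sigma(X)=iX\cdot$, and $\sigma_j=\sigma(e_j)$ for an oriented orthonormal frame. We choose the Clifford module so that
\[\sigma(X)\sigma(Y)=\ip XY+i\sigma(X\times Y).\]
The other choice has the same zero modes. Hermitian products are antilinear in the first entry. With $\nabla^A=\nabla-iA$ we set
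\[\D_A:=\D-\sigma(A)=-i\sum_j\sigma_j\nabla^A_{e_j},\]
so that \eqref{zm} reads $\D_A\varphi=0$. The Schr\"odinger--Lichnerowicz formula is
\begin{equation}\label{SL}
\D_A^2=(\nabla^A)^*\nabla^A+\tfrac32-\sigma(\curl A).
\end{equation}
The \emph{current} of a spinor is the vector field $J$ with $\ip JX=\ip{\varphi}{\sigma(X)\varphi}$. It satisfies $|J|=|\varphi|^2$ and $\sigma(J)\varphi=|\varphi|^2\varphi$.

The eigenvalues of $\D$ are $\pm(\frac32+l)$, $l=0,1,\dots$. The eigenspace $\cK$ of $\frac32$ is two-dimensional and consists of the Killing spinors with $\nabla_X\varphi=\frac i2\sigma(X)\varphi$. They trivialize the spinor bundle. The currents of the elements of $\cK$ of length one are exactly the Hopf fields. For a Hopf field $\xi$, the map $\sigma(\xi)$ preserves $\cK$ and has eigenvalues $\pm1$ there.

The zero modes of multiples of $\xi$ are known \cite{ES}, and we recall the computation. In the above trivialization $\D_{t\xi}=\frac32+2\sigma\cdot L-t\sigma_3$, where $L$ is the angular momentum on $L^2(SU(2))$. The representation of spin $j$ occurs $2j+1$ times. Diagonalizing $L_3+\frac12\sigma_3$ on it gives the eigenvalues
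\[
\tfrac32+2j\pm t,\qquad \tfrac12\pm\sqrt{(2M-t)^2+(2j+1)^2-4M^2}\quad(|M|\le j-\tfrac12).
\]
The square root is at least $2$. Hence, for $t>0$,
\begin{equation}\label{hopf}
\dim\ker\D_{t\xi}=l+1\ \text{ if }t=l+\tfrac32\text{ with }l\in\{0,1,\dots\},\qquad \ker\D_{t\xi}=0\ \text{ otherwise}.
\end{equation}

\subsection{Eigenvalues and zero modes}
For smooth $A$ the operator $\D_A$ is a bounded symmetric perturbation of $\D$. Since the space of potentials is contractible, the eigenvalues can be listed with multiplicity as continuous functions $\lambda_j(A)$, $j\in\mathbb Z$, non-decreasing in $j$, with $\lambda_0(0)=-\frac32$ and $\lambda_1(0)=\frac32$. We use two standard facts from perturbation theory \cite{Ka}. First,
\begin{equation}\label{lip}
|\lambda_j(A)-\lambda_j(A')|\le\|A-A'\|_{L^\infty}.
\end{equation}
Second, along a $C^1$ path $A_s$, for almost every $s$ there is an $L^2$-normalized eigenspinor for $\lambda_j(A_s)$ whose current $J$ satisfies
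\begin{equation}\label{FH}
\frac{d}{ds}\lambda_j(A_s)=-\int_{\Sp^3}\ip{\dot A_s}{J}.
\end{equation}
The integer $n(A):=\max\{j:\lambda_j(A)\le0\}$ is the net downward spectral flow from $\D$ to $\D_A$. If $1\le j\le n(A)$, then $\lambda_j(tA)=0$ for some $t\in(0,1]$. Therefore
\begin{equation}\label{Zn}
Z(A)\ge n(A),\qquad\text{and}\qquad \lambda_1(A)\le0\ \Longrightarrow\ t_1(A)\le1 .
\end{equation}

\begin{lemma}\label{limit}
If $A_j\to A$ in $L^3$, then $t_1(A)\le\liminf t_1(A_j)$.
\end{lemma}

\begin{proof}
The operator $K_A=\D^{-1}\sigma(A)$ on $L^3$ satisfies $\|K_A\|\le C\|A\|_{L^3}$, because $\D^{-1}$ maps $L^{3/2}$ into $W^{1,3/2}\subset L^3$. It is compact for smooth $A$, and hence for all $A\in L^3$. Zero modes lie in every $L^p$ with $p<\infty$ \cite[Appendix A]{WZ1}, so the zero modes of $tA$ are the non-zero fixed points of $tK_A$. In particular the minimum defining $t_1$ exists.

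Let $\varphi_j=t_jK_{A_j}\varphi_j$ with $\|\varphi_j\|_{L^3}=1$ and $t_j\to t<\infty$. A subsequence of $K_A\varphi_j$ converges, and so does the same subsequence of $\varphi_j$. Its limit satisfies $\varphi=tK_A\varphi$ and has norm one, so $t>0$.
\end{proof}

\subsection{Conformal invariants}
The quantities $t_1$ and $Z$ do not change under $A\mapsto\Phi^*A+df$; see \cite[Section 2]{WZ1}. To treat the other quantities we pass to the unit ball $\mathbb B\subset\R^4$, with polar coordinates $(e^s,\omega)$. For $a\in E_{\pm k}$, $k\ge2$, let $\hat a=e^{ks}a$. This is a Lipschitz one-form on $\overline{\mathbb B}$, and
\[d\hat a=ke^{ks}(ds\wedge a\pm *a)\]
is closed and self-dual, respectively anti-self-dual. Its Cartesian components are therefore harmonic. The map $a\mapsto d\hat a$ identifies $E_2$ with the constant self-dual forms, and $|d\hat\xi|=2\sqrt2$. For $A\in L^3$ put
\[F_A:=\sum_{k\ge2}d\hat a_k .\]
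The series converges locally uniformly in $\mathbb B$ and depends continuously on $A$.

\begin{lemma}\label{conf}
Let $\Phi$ be an orientation preserving conformal map of $\Sp^3$.
\begin{enumerate}
\item $\Phi^*$ preserves the fields of positive helicity in $L^3$. For smooth $A$, one has $\cE_-(\Phi^*A)=\cE_-(A)$.
\item For $A\in L^3$,
\begin{equation}\label{musup}
2\sqrt2\,\mu(A)=\sup_{x\in\mathbb B}(1-|x|^2)^2|F_A(x)|.
\end{equation}
In particular $\mu(\xi)=1$, and $\mu(A)>0$ if $A_+\ne0$.
\item $\mu(A)$ is finite. If it is positive, the supremum in \eqref{mu} is attained.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $\Phi$ extends conformally to $\mathbb B$ and preserves self-duality. If $a\in E_k$ and $b\in E_{k'}$ with $kk'<0$, then
\[
k'\int_{\Sp^3}\ip{\Phi^*a}{b}=\int_{\Sp^3}\Phi^*a\wedge db=\int_{\mathbb B}\Phi^*d\hat a\wedge d\hat b=0 .
\]
Hence $(\Phi^*A)_\pm$ and $\Phi^*A_\pm$ differ by a gradient when $A$ is smooth. Since $\cE_-(A)=-\int A_-\wedge dA_-$, part (1) follows for smooth fields. Its first assertion extends to $L^3$ by density.

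By Stokes' theorem and the mean value property,
\[
2\int_{\Sp^3}\ip{\Phi^*A}{\xi}=\int_{\mathbb B}\Phi^*F_A\wedge d\hat\xi=\frac{\pi^2}2\ip{(\Phi^*F_A)(0)}{d\hat\xi}
\]
for smooth $A$. The two outer terms are continuous in $A\in L^3$, so they agree in general. If $\Phi(0)=x$, then $|(\Phi^*F_A)(0)|=(1-|x|^2)^2|F_A(x)|$. Rotations act transitively on self-dual forms of a given length, and (2) follows.

For (3), write $2\int\ip{\Phi^*A}{\xi}=\int A\wedge(\Phi^{-1})^*d\xi$. The forms $(\Phi^{-1})^*d\xi$ have constant $L^{3/2}$ norm. They tend weakly to zero when $\Phi$ leaves every compact set.
\end{proof}

Consequently, if $\mu(A)>0$, a conformal map and a gauge transformation reduce us to
\begin{equation}\label{normal}
A=A_++A_-,\qquad |a_2|=\mu(A).
\end{equation}

\begin{remark}\label{flat}\rm
Let $A$ be a Schwartz field on $\R^3$ with $ik\times\hat A=|k|\hat A$ and with Fourier support away from $0$. On the half-space $\{s<0\}$, the one-form $e^{s|\nabla|}A$ decays rapidly and has self-dual differential. The first step of the preceding proof shows that its stereographic image has positive helicity. Such fields are dense among the $L^3$ fields satisfying the Fourier condition. Moreover \eqref{test} implies $\mu(A)\ge\frac32$, because $\int A\wedge d(\frac32\xi)=3\int\ip A\xi$.
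\end{remark}

\section{A monotonicity formula}

The following estimate is the main step.

\begin{proposition}\label{key}
Let $A$ be any smooth vector field. Suppose that $\D_A\varphi=\lambda\varphi$ with $|\lambda|<\frac32$ and $\|\varphi\|_{L^2}=1$. Then the current of $\varphi$ satisfies
\begin{equation}\label{keyineq}
\int_{\Sp^3}\ip{\curl A}{J}\ \ge\ 3-2|\lambda| .
\end{equation}
If $\lambda>0$ and equality holds, then $A=(\frac32-\lambda)\xi'+df$ for a Hopf field $\xi'$.
\end{proposition}

\begin{proof}
By \eqref{SL},
\begin{equation}\label{k1}
\int\ip{\curl A}{J}=\int|\nabla^A\varphi|^2+\frac32-\lambda^2 .
\end{equation}
We estimate the first term on the right in terms of $J$ alone.

\emph{Step 1.} Put $\rho=|\varphi|^2$ and $P_j=\re\ip{\varphi}{-i\nabla^A_{e_j}\varphi}$. The eigenvalue equation gives
\[\dv J=2\re\ip{\varphi}{i\D_A\varphi}=0,\qquad
\lambda J_k=\re\ip{\varphi}{\sigma_k\D_A\varphi}=P_k+\tfrac12(\curl J)_k .\]
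On $\Omega=\{\rho>0\}$ the spinors $i\varphi,\sigma_1\varphi,\sigma_2\varphi,\sigma_3\varphi$ form a real orthogonal basis, each of squared length $\rho$. The real inner products of $\nabla^A_{e_j}\varphi$ with them are $P_j$ and $\frac12\nabla_jJ_k$. Hence
\begin{equation}\label{k2}
4\rho\,|\nabla^A\varphi|^2=|\nabla J|^2+|\curl J-2\lambda J|^2\qquad\text{on }\Omega .
\end{equation}

\emph{Step 2.} On $\Omega$ write $J=\rho\nu$ with $|\nu|=1$, and set
\[\kappa=\nabla_\nu\nu,\qquad\theta=\dv\nu,\qquad\tau=\ip{\nu}{\curl\nu}.\]
Let $S$ be the trace-free symmetric part of $\nabla\nu$ restricted to $\nu^\perp$. Since $\dv J=0$, we have $\nabla\log\rho=w-\theta\nu$ with $w\perp\nu$. Then
\begin{gather*}
|\nabla\nu|^2=|\kappa|^2+|S|^2+\tfrac12\theta^2+\tfrac12\tau^2,\qquad
\tr\big((\nabla\nu)^2\big)=|S|^2+\tfrac12\theta^2-\tfrac12\tau^2,\\
\curl J=\rho\,\big(\tau\nu+\nu\times(\kappa-w)\big).
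\end{gather*}
Thus \eqref{k2} becomes
\begin{equation}\label{k3}
\frac{4|\nabla^A\varphi|^2}{\rho}=|w|^2+|\kappa|^2+|\kappa-w|^2+|S|^2+\tfrac32\theta^2+\tfrac12\tau^2+(\tau-2\lambda)^2 .
\end{equation}
Commuting derivatives gives Raychaudhuri's identity
\[\dv\kappa=\nu(\theta)+\tr\big((\nabla\nu)^2\big)+\mathrm{Ric}(\nu,\nu).\]
Since $\mathrm{Ric}(\nu,\nu)=2$ and $\dv J=0$, the vector field $X=\rho\kappa-\theta J$ satisfies
\begin{equation}\label{k4}
\dv X=\rho\,\big(2+|S|^2+\tfrac12\theta^2-\tfrac12\tau^2+\ip w\kappa\big).
\end{equation}

\emph{Step 3.} We claim that $\int_\Omega\dv X=0$. By \eqref{k3} and \eqref{k4}, $\dv X$ is bounded on $\Omega$. Moreover $|X|+|\nabla\rho|\le C|\nabla J|\le C\sqrt\rho$. Let $\eta$ be a smooth function equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Then
\[
\Big|\int\eta(\rho/\epsilon)\dv X\Big|\le\frac C\epsilon\int_{\{\epsilon\le\rho\le2\epsilon\}}\rho
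\le 2C\,\mathrm{Vol}\{\epsilon\le\rho\le2\epsilon\}.
\]
The right side tends to $0$ as $\epsilon\to0$, which proves the claim.

\emph{Step 4.} Multiply \eqref{k3} by $\rho$ and add $3-2|\lambda|$ times \eqref{k4}. The terms containing $\tau$ combine to
\[|\lambda|\tau^2-4\lambda\tau=|\lambda|(\tau-2\,\mathrm{sgn}\,\lambda)^2-4|\lambda|.\]
We obtain
\[
4|\nabla^A\varphi|^2+(3-2|\lambda|)\dv X=\rho\,\big(4\lambda^2-8|\lambda|+6+\cQ\big),
\]
where
\[
\cQ=2|w|^2+2|\kappa|^2+(1-2|\lambda|)\ip w\kappa+(3-|\lambda|)\theta^2+(4-2|\lambda|)|S|^2+|\lambda|(\tau-2\,\mathrm{sgn}\,\lambda)^2 .
\]
For $|\lambda|<\frac32$ we have $|1-2|\lambda||<2$, so $\cQ\ge0$. Integrating over $\Omega$ and using \eqref{k1},
\[
\int\ip{\curl A}{J}\ge3-2|\lambda|+\frac14\int_\Omega\rho\,\cQ .
\]
This proves \eqref{keyineq}.

Suppose that $\lambda>0$ and equality holds. Then $w=\kappa=0$, $\theta=0$ and $\tau=2$ on $\Omega$. Hence $\rho$ is locally constant on $\Omega$, and therefore constant on $\Sp^3$. Also $\curl\nu=2\nu$, so $\nu$ is a Hopf field. Let $\varphi_0\in\cK$ have current $J$. As $\Sp^3$ is simply connected, $\varphi=e^{if}\varphi_0$ for a smooth real function $f$. The eigenvalue equation now reads
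\[\sigma(A-df)\varphi_0=(\tfrac32-\lambda)\varphi_0=(\tfrac32-\lambda)\sigma(\nu)\varphi_0 .\]
It follows that $A-df=(\frac32-\lambda)\nu$.
\end{proof}

For a divergence-free field $A\in L^3$ define
\begin{equation}\label{flow}
A_s:=e^{s|\curl|}A=\sum_{|k|\ge2}e^{|k|s}a_k,\qquad s\le0 .
\end{equation}
For $s<0$ this is a smooth path of smooth fields. On divergence-free fields $|\curl|$ is the square root of the Hodge Laplacian, so subordination to the heat semigroup gives $A_s\to A$ in $L^3$ as $s\uparrow0$. If $A$ is smooth, the convergence is smooth. If $A$ has positive helicity, then $\dot A_s=\curl A_s$.

To integrate \eqref{speed}, we introduce the continuous non-increasing function $G:(-\infty,\frac32)\to(0,\infty]$ given by
\[
G(\lambda)=\begin{cases}\frac32-\lambda,&0\le\lambda<\frac32,\\[2pt] \frac9{6+4\lambda},&-\frac32<\lambda\le0,\\[2pt] \infty,&\lambda\le-\frac32 .\end{cases}
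\]
It satisfies $(3-2|\lambda|)G'=-2G$ on $(-\frac32,\frac32)$, and $G(\lambda)\ge\frac32$ exactly when $\lambda\le0$.

\begin{proposition}\label{mono}
Let $A\in L^3$ be divergence-free and of positive helicity.
\begin{enumerate}
\item If $s_0<0$ and $\lambda_j(A_{s_0})<\frac32$, then $\lambda_j(A_s)<\frac32$ on $[s_0,0)$, and $e^{-2s}G(\lambda_j(A_s))$ is non-decreasing there.
\item If $m=|a_2|>0$, then $\lambda_1(A_s)<\frac32$ and $G(\lambda_1(A_s))\ge me^{2s}$ for all $s<0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\lambda(s)=\lambda_j(A_s)$, a locally Lipschitz function. By \eqref{FH} and Proposition \ref{key}, inequality \eqref{speed} holds almost everywhere on the set where $|\lambda|<\frac32$. So $\lambda$ is strictly decreasing on each component of this set. It can neither leave $(-\frac32,\frac32)$ upwards nor enter it from below. While it lies in this interval,
\[\frac d{ds}G(\lambda)=G'(\lambda)\dot\lambda\ge2G(\lambda).\]
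This proves (1).

As $s\to-\infty$ we have $A_s=e^{2s}a_2+O(e^{3s})$ uniformly. Since $\sigma(a_2)$ preserves $\cK$ with eigenvalues $\pm m$, we have $\lambda_1(e^{2s}a_2)=\frac32-me^{2s}$ for very negative $s$. By \eqref{lip},
\[\lambda_1(A_s)=\tfrac32-me^{2s}+O(e^{3s}).\]
Hence $e^{-2s}G(\lambda_1(A_s))\to m$, and (2) follows from (1).
\end{proof}

\section{Existence of zero modes and the equality case}

\begin{proof}[Proof of Theorem \ref{main}]
Lemma \ref{conf} gives $0<\mu(A)<\infty$. By \eqref{normal} and scaling, we may assume that $A$ is divergence-free and that $|a_2|=\mu(A)=\frac32$. We must show that $t_1(A)\le1$.

Fix $s<0$ and apply Proposition \ref{mono}(2) to $e^{-2s}A$. It gives $G(\lambda_1(e^{-2s}A_s))\ge\frac32$, that is, $\lambda_1(e^{-2s}A_s)\le0$. By \eqref{Zn}, $t_1(A_s)\le e^{-2s}$. Letting $s\uparrow0$ and using Lemma \ref{limit}, we obtain $t_1(A)\le1$.

Assume now that $t_1(A)=1$. We claim that
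\begin{equation}\label{exact}
e^{-2s}G(\lambda_1(A_s))=\tfrac32\qquad\text{for all }s<0 .
\end{equation}
Otherwise the left side exceeds $\frac32$ at some $s_0<0$. By continuity the same is true for $cA$ in place of $A$, with some $c<1$. Proposition \ref{mono}(1) then gives $\lambda_1(cA_s)\le0$ for all $s<0$ close to $0$. Thus $t_1(A_s)\le c$, and Lemma \ref{limit} yields $t_1(A)\le c$, a contradiction.

By \eqref{exact}, $\lambda(s)=\lambda_1(A_s)=\frac32(1-e^{2s})$. This lies in $(0,\frac32)$ and satisfies $\dot\lambda=-(3-2\lambda)$. Choose $s$ at which \eqref{FH} holds. The corresponding eigenspinor gives equality in \eqref{keyineq}, so $A_s=\frac32e^{2s}\xi'+df$ for a Hopf field $\xi'$. Since $A_s$ is divergence-free, $df=0$, and \eqref{flow} gives $A=\frac32\xi'$. All Hopf fields are rotations of $\xi$, so the original field has the stated form.

Conversely, $t_1(\xi)=\frac32$ by \eqref{hopf}, and $\mu(\xi)=1$ by Lemma \ref{conf}. By invariance, equality holds for every field of the stated form.
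\end{proof}

\begin{proof}[Proof of Theorem \ref{general}(1)]
We may assume $A=A_++A_-$. The hypothesis implies $m\ge\frac32$. Apply Proposition \ref{mono}(2) to $A_+$ and let $s\uparrow0$. We get $G(\lambda_1(A_+))\ge m$, that is, $\lambda_1(A_+)\le\frac9{4m}-\frac32$. By \eqref{lip},
\[\lambda_1(A)\le\frac9{4m}-\frac32+\|A_-\|_{L^\infty}\le0,\]
and we conclude by \eqref{Zn}.
\end{proof}

\section{The number of zero modes}

We use three known results.

\smallskip
\noindent(a) \emph{Index and spectral flow} \cite{APS}. Let $A_s$, $s_0\le s\le s_1$, be a smooth path. Consider $\partial_s+\D_{A_s}$ with the boundary conditions that $\chi(s_0)$ lie in the non-positive spectral subspace of $\D_{A_{s_0}}$ and $\chi(s_1)$ in the positive spectral subspace of $\D_{A_{s_1}}$. This problem is elliptic and has index $n(A_{s_0})-n(A_{s_1})$.

\smallskip
\noindent(b) \emph{The Cwikel--Lieb--Rozenblum bound for dominated semigroups} \cite{RS}. Let $H,H_0\ge0$ be self-adjoint with $|e^{-tH}u|\le e^{-tH_0}|u|$ and $\|e^{-tH_0}\|_{L^1\to L^\infty}\le Kt^{-2}$ for all $t>0$. For $V\ge0$, the operator $H-V$ has at most $CK\int V^2$ negative eigenvalues.

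\smallskip
\noindent(c) \emph{Taubes' estimate} \cite[Proposition 5.5]{Ta}; see also the introduction of \cite{Ts}. There are constants $q<2$ and $C$ such that every smooth $A$ satisfies
\begin{equation}\label{taubes}
n(A)\ge\frac1{8\pi^2}\int\ip A{\curl A}-C\big(1+\|A\|_{C^3}\big)^q .
\end{equation}
In these references the estimate is two-sided and is written for the connection on the determinant line, whose potential is $2A$. The sign of the main term in our conventions is fixed by \eqref{hopf}. A kernel of $\D_A$ does not affect \eqref{taubes}, because $n$ is upper semicontinuous and $\D_{tA}$ is invertible for a dense set of $t$.

\smallskip
The error in \eqref{taubes} is useless for a rough field. We therefore apply it to $A_{-\delta}$, which is controlled by $\mu$ and $\cE_-$. The next lemma shows that little spectral flow is lost between $A_{-\delta}$ and $A$.

\begin{lemma}\label{loss}
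For every $\delta>0$ there is a constant $C_\delta$ such that every smooth divergence-free $A$ satisfies
\[n(A)\ge n(A_{-\delta})-C_\delta\,\cE_-(A).\]
\end{lemma}

\begin{proof}
Let $W=[-\delta,0]\times\Sp^3$. Let $\chi\ne0$ solve $\dot\chi+\D_{A_s}\chi=0$ on $W$ with the boundary conditions in (a). Expanding the square and using \eqref{SL},
\[
0=\int_W\Big(|\dot\chi|^2+|\nabla^{A_s}\chi|^2+\tfrac32|\chi|^2+\ip{\chi}{\sigma(\dot A_s-\curl A_s)\chi}\Big)
+\Big[\int_{\Sp^3}\ip\chi{\D_{A_s}\chi}\Big]_{s=-\delta}^{s=0}.
\]
The boundary term is non-negative. By \eqref{flow}, $\dot A_s-\curl A_s=2\sum_{k\ge2}ke^{ks}a_{-k}$. Its length $V$ therefore satisfies
\[\int_WV^2\le2\cE_-(A).\]
In the trivialization by $\cK$ we have $\nabla^{A_s}=d-iA_s+\frac i2\sigma$, and hence
\[|\nabla^{A_s}\chi|^2\ge\tfrac12|(d-iA_s)\chi|^2-\tfrac34|\chi|^2 .\]
It follows that
\[
\int_W\Big(|\dot\chi|^2+|(d-iA_s)\chi|^2+|\chi|^2-2V|\chi|^2\Big)<0 .
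\]
Let $H$ be the scalar magnetic Neumann Laplacian on $W$ plus one. The space of solutions is thus a negative subspace for two copies of $H-2V$. By the diamagnetic inequality, (b) applies with $H_0=-\Delta_W+1$ and a constant $K$ depending only on $\delta$. So the space of solutions has dimension at most $C_\delta\cE_-(A)$. By (a), its dimension is at least $n(A_{-\delta})-n(A)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}(2)]
Write $\mu=\mu(A)$ and $\cE_-=\cE_-(A)$. We may assume $\mu>0$. By Lemma \ref{conf} we may also assume \eqref{normal}. Choose $\delta>0$ with $e^{-4\delta}\ge1-\epsilon$. Keeping only $a_2$ among the positive components,
\[
\int\ip{A_{-\delta}}{\curl A_{-\delta}}\ge4\pi^2e^{-4\delta}\mu^2-\cE_- .
\]

The two-form $d(A_+)_{-\delta}$ is the pull-back of $F_A$ under $\omega\mapsto e^{-\delta}\omega$. The components of $F_A$ are harmonic and, by \eqref{musup}, bounded by $2\sqrt2\,\mu\,(1-|x|^2)^{-2}$. Interior estimates for harmonic functions, followed by the Schauder estimate for a divergence-free field in terms of its curl, give $\|(A_+)_{-\delta}\|_{C^3}\le C_\delta\,\mu$. Directly from \eqref{flow}, $\|(A_-)_{-\delta}\|_{C^3}\le C_\delta\,\cE_-^{1/2}$.

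Combining \eqref{Zn}, Lemma \ref{loss} and \eqref{taubes}, we find
\[
Z(A)\ge\frac{1-\epsilon}2\,\mu^2-C_\delta\,\cE_--C_\delta\big(1+\mu+\cE_-^{1/2}\big)^q .
\]
Since $q<2$, Young's inequality gives \eqref{count}.

Finally, let $A=t\xi$ with $t=l+\frac32$. Then $\mu(A)=t$ and $\cE_-(A)=0$, while \eqref{hopf} gives
\[Z(A)=\tfrac12(l+1)(l+2)=\tfrac12t^2-\tfrac18 .\]
Hence the constant $\frac12$ is optimal.
\end{proof}

\section{Generalizations and questions}

\subsection{Non-abelian fields}
Consider a smooth self-dual unitary connection on $\overline{\mathbb B}\times\C^r$, in radial gauge. Its restrictions $A_s$ to the spheres of radius $e^s$ take values in Hermitian matrices. They satisfy $\dot A_s=B_s$, where $B_s=\curl A_s-iA_s\times A_s$, and \eqref{SL} holds with $B_s$ in place of $\curl A$. As $s\to-\infty$,
\[A_s=e^{2s}A^0+O(e^{3s}),\]
where $A^0\in E_2\otimes\mathrm{Herm}(r)$ is determined by the curvature at the origin. Let $m$ be the largest eigenvalue of $\sigma(A^0)$ on $\cK\otimes\C^r$. For $r=1$ this is $|a_2|$.

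\begin{theorem}
If $m\ge3$, then $\D_{A_s}$ has a kernel for some $s\le0$. For $r\ge2$ the constant $3$ is optimal.
\end{theorem}

\begin{proof}
For a normalized eigenspinor, $\int|\nabla^{A_s}\varphi|^2\ge\frac13\lambda^2$ by the Cauchy--Schwarz inequality. As in Section 3, this gives $\dot\lambda\le\frac23\lambda^2-\frac32$ almost everywhere. Hence $y=(3-2\lambda_1)/(3+2\lambda_1)$ satisfies $\dot y\ge2y$ while $0<\lambda_1<\frac32$. As $s\to-\infty$ we have $e^{-2s}y\to m/3$. If $m\ge3$, then $y$ reaches $1$, and so $\lambda_1$ reaches $0$, at some $s\le0$.

For optimality take an oriented orthonormal frame $\xi_1,\xi_2,\xi_3$ of Hopf fields and the Pauli matrices $\tau_b$. Set
\[A_s=-\frac{ce^{2s}}{1+ce^{2s}}\sum_b\xi_b\otimes\tau_b,\qquad c>0 .\]
This is the basic $SU(2)$ instanton, and it has $m=3c$. If $c<1$, then $\|\sigma(A_s)\|\le3c/(1+c)<\frac32$, so there is no kernel. For $r>2$, add a trivial summand.
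\end{proof}

The abelian threshold $\frac32$ is thus exactly half of the non-abelian one.

\subsection{Two questions}
Let $\cE_+(A)=\sum_{k\ge2}k\|a_k\|_{L^2}^2$. Every field $(l+\frac32)\xi$ satisfies $\cE_+=\pi^2(8n+1)$.

\smallskip
\noindent\emph{Question 1.} Does $\cE_+(A)\ge\pi^2(8n(A)+1)$ hold whenever $n(A)\ge1$? This would be an upper bound complementary to \eqref{count}.

\smallskip
\noindent\emph{Question 2.} In Theorem \ref{general}(1), can $\|A_-\|_{L^\infty}$ be replaced by $(2\pi^2)^{-1/3}\|A_-\|_{L^3}$?

\appendix
\section{The regularity at the endpoint}

A zero mode in $L^p$ with $p>\frac n{n-1}$ and $A\in L^n$ lies in every $L^r$ with $r<\infty$ \cite{FL1,WZ1}. Under different hypotheses on the potential, endpoint results in low dimensions are proved in \cite{DRW}. For general $A\in L^n$ both the regularity and the lower bound for $\|A\|_{L^n}$ fail at the endpoint.

\begin{proposition}
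Let $n\ge3$ and $\epsilon>0$. There are a real vector field $A$ on $\Sp^n$ with $\|A\|_{L^n}<\epsilon$ and a distributional solution $\varphi\in L^{n/(n-1)}$ of $\D\varphi=iA\cdot\varphi$ that lies in no $L^p$ with $p>\frac n{n-1}$.
\end{proposition}

\begin{proof}
We work first on $\R^n$, where the equation reads $\sum_j\sigma_j\partial_j\varphi=i\sigma(A)\varphi$. For a large constant $L$ put
\[r=|x|,\qquad \ell=L+\log(1+r^2),\qquad h=\ell^{-2}.\]
Let $I$ be the standard complex structure on $\R^{2[n/2]}$. Choose a unit vacuum spinor $\psi_0$, so that $\sigma(Iy)\psi_0=i\sigma(y)\psi_0$ for all $y\in\R^{2[n/2]}$.

If $n$ is even, then $\varphi=\ell^{-1}\psi_0$ and $A=I\nabla\log\ell$ solve the equation.

If $n$ is odd, write $x=(y,z)$, $u=|y|$ and $e=y/u$. Replacing $z$ by $-z$ if necessary, we have $\sigma(e_n)\psi_0=\psi_0$. The vector field
\[
J=\Big(h+\frac{u^2h'(r)}{(n-1)r}\Big)e_n-\frac{z\,h'(r)}{(n-1)r}\,y=:J_ne_n+J_ue
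\]
is smooth and divergence-free. It satisfies $|J-he_n|\le Ch/\ell$ and $|\nabla J|\le Ch/((1+r)\ell)$. For large $L$ define real functions $\alpha>0$ and $\beta$ by $(\alpha+i\beta)^2=J_n+iJ_u$. With $\psi_1=\sigma(e)\psi_0$, set
\[\varphi=\alpha\psi_0+\beta\psi_1=\alpha\psi_0+\frac1{2\alpha}\sigma(J_ue)\psi_0 .\]
This spinor is smooth. For any real function $a$,
\[
\sum_j\sigma_j\partial_j\varphi=\Big(\alpha_z+\beta_u+\frac{n-2}u\beta\Big)\psi_0+(\alpha_u-\beta_z)\psi_1,
\qquad i\sigma(aIe)\varphi=a(\beta\psi_0-\alpha\psi_1).
\]
The scalar product of the coefficient vector in the first expression with $(\alpha,\beta)$ is $\frac12\dv J=0$. So the two expressions agree for a suitable real $a$, and we put $A=aIe$.

In both cases $|\varphi|$ is comparable to $\ell^{-1}$, and
\[|A|=\frac{|\D\varphi|}{|\varphi|}\le\frac C{(1+r)\ell}.\]
Hence $\|A\|_{L^n}^n\le CL^{1-n}$, which is less than $\epsilon^n$ for large $L$.

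Now transfer the solution to $\Sp^n$, and let $d$ be the distance to the pole. Near the pole $|\varphi|$ is comparable to $d^{1-n}/(L+|\log d|)$. Thus $\varphi\in L^{n/(n-1)}$, and $\varphi$ lies in no better $L^p$. By H\"older's inequality $A\cdot\varphi\in L^1$. Cutting off a test spinor at distance $\delta$ from the pole produces an error of at most
\[\frac C\delta\int_{\{\delta<d<2\delta\}}|\varphi|\le\frac C{|\log\delta|},\]
which tends to zero. So the equation holds on all of $\Sp^n$.
\end{proof}

\end{document}
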